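# Fault-Tolerant Distance Labels Without Expanders

Claude

*Autonomous unpublished manuscript*

**Abstract.** Haeupler, Long, Roeyskoe and Saranurak gave deterministic distance labels that tolerate $f$ edge failures, with stretch $O(k^4)$ and size $\tilde O(f^4n^{1/k})$. Their proof builds a nested hierarchy of length-constrained expanders. We give a short, self-contained proof that uses only ball growing, greedy hitting sets and multiplicative weights. It also improves the stretch to $O(k^2)$ and the size to $\tilde O(fn^{1/k})$.

## 1. Introduction

A *fault-tolerant distance labeling* assigns a label to each vertex and edge of an undirected graph $G$. Given only the labels of two vertices $p,q$ and of a set $F$ of at most $f$ edges, a decoder must approximate $\mathrm{dist}_{G-F}(p,q)$. The approximation factor is called the *stretch*. Throughout, $\tilde O$ hides a fixed power of $\log n$.

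### Previous results

Dory and Parter [DP21] obtained randomized labels of size $\tilde O(n^{1/k})$ and stretch $O(kf)$ by a reduction to connectivity labels. They asked for stretch independent of $f$. Deterministic connectivity labels of $O(\log^2 n)$ bits are now known [LPS26], but the reduction still loses a factor $f$ in the stretch.

Haeupler, Long, Roeyskoe and Saranurak answered the question [HLRS26, Theorem 1.1]. Their labels have stretch $O(k^4)$, size $\tilde O(f^4n^{1/k})$ and decoding time $\tilde O(f^5n^{1/k})$, and are computed in deterministic polynomial time. With exponential construction time, their stretch improves to $O(k^3)$.

Long [Lon26] later handled vertex failures, using length-constrained vertex expanders. His labels are randomized, with stretch $O(k^6)$ and size $f^3n^{1/k}\log^{O(k)}n$. To my knowledge, the original proof of the theorem of [HLRS26] is the only one so far.

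### What is new

We give an elementary proof of the following statement. It implies [HLRS26, Theorem 1.1] and improves its stretch, size and decoding time.

**Theorem 1.** *Let $k,f\ge1$, and let $G$ be an undirected $n$-vertex graph with edge lengths in $[1,\mathrm{poly}(n)]$. In deterministic polynomial time one can compute vertex and edge labels of $\tilde O(fn^{1/k})$ bits with the following property. Given only the labels of any two vertices $p,q$ and any set $F$ of at most $f$ edges, a deterministic decoder returns $\hat d$ with*
$$\mathrm{dist}_{G-F}(p,q)\le \hat d\le O(k^2)\cdot \mathrm{dist}_{G-F}(p,q).$$
*In particular, $\hat d=\infty$ exactly when $p$ and $q$ are disconnected in $G-F$. The decoding time is near-linear in the size of these labels, and hence $\tilde O(f^2n^{1/k})$.*

The proof has two steps.

1. We build labels that are correct for *every* failure set, but whose edge labels are short only *on average* (Section 3). The labels list walks of $G$. The decoder discards the walks that contain a failed edge and runs Dijkstra's algorithm on the rest.
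2. We repeat this construction $O(f\log n)$ times, reweighting the edges so that each edge has a long label only $O(\log n)$ times (Section 4). Long labels are thrown away. Any $f$ edges still have a repetition in which all their labels were kept.

The proof in [HLRS26] relies on the routing characterization of length-constrained expanders, a length-constrained flow algorithm, a bound on unions of sparse moving cuts, and the nested hierarchy. It also uses Euler-tour labels, the restoration theorem of [ABKCM02], and a derandomized two-sided sampling lemma. None of these is needed here. Apart from shortest-path computation, everything we use is proved below.

### Credit for ideas

Several ideas come from [HLRS26]: storing the labels of other vertices inside edge labels, cutting the replacement path at those vertices, hitting shortest paths with selected edges, and climbing through levels of covers from both ends of a subpath.

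Lemma 2 is the sparse cover of Awerbuch and Peleg [AP90]. Lemma 3 combines greedy path cutting, as in [ABKCM02], with detours through endpoints of failed edges, as in [CCFK17]. Lemma 4 uses the greedy hitting set algorithm [Lov75]. Adding two metrics to control both is standard; see, for example, [HHZ21]. So is the use of multiplicative weights to exploit a weighted-average guarantee [Räc08, AHK12], which [LPS26] applies to cycle bases to obtain connectivity labels.

## 2. Three elementary lemmas

Let $G=(V,E)$ have lengths $\ell$, with $n\ge2$ vertices and $1\le m\le \mathrm{poly}(n)$ edges. Parallel edges are allowed. We may assume $f\le m$. We may also assume that lengths are integers, since rounding up costs a factor of at most 2. Sizes are measured in words of $O(\log n)$ bits. For a function $g$ on edges and a walk $Q$, we write $g(Q)$ for the sum of $g$ along $Q$, with multiplicity.

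Let $k$ be an integer with $1\le k\le\log_2 n$, and put
$$b=\lceil (n+3m)^{1/k}\rceil .$$
We will obtain stretch $96k^2$ and size $\tilde O(fb^5)$. This suffices. Indeed, $b=O(n^{c/k})$ for a constant $c$, so Theorem 1 with parameter $K$ follows by taking $k=\min\{\lceil 5cK\rceil,\lfloor\log_2 n\rfloor\}$.

All trees below are rooted subgraphs of $G$. A *root path* is the tree path from a vertex to the root.

**Lemma 2 (covers).** *For any positive edge lengths $\mu$, one can compute in polynomial time a family of trees such that:*

- *every root path has $\mu$-length at most $2k$;*
- *for every vertex $v$, some tree contains the unit ball of $v$, that is, all vertices within $\mu$-distance $1$ of $v$;*
- *every vertex lies in $O(b\log n)$ trees.*

*Proof.* Call $v$ *served* once an output tree contains its unit ball. We work in phases. A phase starts with $G'=G$ and with $R$ the set of unserved vertices, and repeats the following step until $R$ is empty.

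Pick $z\in R$, and let $N(\rho)$ be the ball of radius $\rho$ around $z$ in $G'$. Since $b^k\ge n$, some $i\in\{0,\dots,k-1\}$ satisfies
$$|N(2i+2)\cap R|\le b\,|N(2i)\cap R|.$$
Output a shortest-path tree of $N(2i+1)$ rooted at $z$. Delete $N(2i+1)$ from $G'$, and delete $N(2i+2)$ from $R$.

The unit ball in $G$ of every vertex remaining in $R$ stays inside $G'$, because a vertex of $R$ whose unit ball meets $N(2i+1)$ lies in $N(2i+2)$. Hence each step serves $N(2i)\cap R$, which is at least a $1/b$ fraction of the vertices it removes from $R$. Each phase therefore serves at least a $1/b$ fraction of the unserved vertices, so there are $O(b\log n)$ phases. The trees of one phase are vertex-disjoint. ∎

For each ordered pair $x,y$ of connected vertices, fix a shortest path $\pi(x,y)$ in $G$ with respect to $\ell$. A *basic path* is a single edge or a subpath of some $\pi(x,y)$, traversed in either direction. There are polynomially many basic paths.

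A walk is *tame* if it is a concatenation of at most four basic paths. Subwalks and reversals of tame walks are tame.

**Lemma 3 (detours).** *Let $F\subseteq E$, and let $Z$ consist of $p$, $q$ and the endpoints of the edges of $F$. Suppose $D=\mathrm{dist}_{G-F}(p,q)$ is finite. Then $G-F$ contains a $p$–$q$ walk of length at most $3D$ that is a concatenation of tame walks, each with both ends in $Z$.*

*Proof.* Let $P$ be a shortest $p$–$q$ path in $G-F$, and put $x_0=p$. Given $x_i$ on $P$, if $\pi(x_i,q)$ avoids $F$, set $s=i$ and $B_s=\pi(x_s,q)$, and stop.

Otherwise, let $x_{i+1}$ be the first vertex after $x_i$ on $P$ such that $\pi(x_i,x_{i+1})$ uses an edge of $F$. Let $y_i$ be the predecessor of $x_{i+1}$ on $P$. Define two walks starting at $x_i$:

- $A_i$ is $\pi(x_i,y_i)$ followed by the edge $y_ix_{i+1}$ of $P$;
- $B_i$ is the part of $\pi(x_i,x_{i+1})$ before its first edge of $F$.

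Both avoid $F$, and both have length at most $\ell(P[x_i,x_{i+1}])$. Also $\ell(B_s)\le \ell(P[x_s,q])$, and each of $B_0,\dots,B_s$ ends in $Z$. Writing $\overline{B}$ for the reversal of $B$, concatenate the walks
$$B_0,\qquad \overline{B_0}A_0B_1,\qquad \overline{B_1}A_1B_2,\qquad\dots,\qquad \overline{B_{s-1}}A_{s-1}B_s .$$
Each is tame and has both ends in $Z$. Their total length is at most $3\ell(P)$. ∎

A *weighting* is a rational function $w:E\to[1,\infty)$ whose total $W=\sum_e w(e)$ is at most $3m$. Weights are unrelated to lengths: $w(e)$ will be the price of storing one word in the label of $e$.

**Lemma 4 (ranks).** *Given a weighting $w$, one can compute in polynomial time a function $\mathrm{rank}:E\to\{0,\dots,k-1\}$ such that:*

*(a) for $0\le j<k$, a tame walk whose edges all have rank at most $j$ has weight at most $4b^{j+1}$;*

*(b) $\sum_{a\in E} b^{\mathrm{rank}(a)}=O(kW\log n)$.*

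*Proof.* Put $M_0=E$, so that $|M_0|\le W$. For $1\le j\le k$, we choose a set $M_j$ of edges that meets every basic path of weight at least $b^j$.

If $b^j>W$, there is no such path and we take $M_j=\emptyset$. In particular, $M_k=\emptyset$. Otherwise, an edge drawn with probability $w(e)/W$ lies on any given such path with probability at least $b^j/W$. So some edge always meets at least a $b^j/W$ fraction of the paths not yet met. Choosing edges greedily gives $|M_j|=O((W/b^j)\log n)$.

Let $\mathrm{rank}(a)=\max\{j:a\in M_j\}$. A basic path whose ranks are at most $j$ misses $M_{j+1}$, so it weighs less than $b^{j+1}$. This gives (a). The sum in (b) is at most $\sum_j b^j|M_j|=O(kW\log n)$. ∎

## 3. Labels that are short on average

**Proposition 5.** *There is an integer $\alpha=\tilde O(b^5)$ such that, given any weighting $w$, one can compute in deterministic polynomial time labels $L$ with*
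$$|L(v)|\le\alpha\quad\text{for all }v\in V,\qquad\qquad \sum_{e\in E}w(e)\,|L(e)|\le\alpha W .$$
*For all $p,q\in V$ and every $F\subseteq E$, of any size, the labels of $p$, $q$ and $F$ yield an estimate of $\mathrm{dist}_{G-F}(p,q)$ with stretch $96k^2$. Decoding takes time near-linear in the total size of these labels.*

### 3.1 Construction

**Trees.** A *scale* is a power of two $h$ with $1\le h\le 8n\max_e\ell(e)$. There are $O(\log n)$ scales. For each scale $h$ and each *level* $j\in\{0,\dots,k-1\}$, apply Lemma 2 to
$$\mu(e)=\frac{\ell(e)}{2h}+\frac{w(e)}{8b^{j+1}} .$$
Among the resulting trees, let $T_{h,j}(v)$ be one that contains the unit ball of $v$. For each scale $h$ and vertex $v$, also add the one-vertex tree $T_{h,-1}(v)=\{v\}$, of level $-1$. Trees of different scales or levels are regarded as distinct.

With ranks from Lemma 4, the following hold for all scales $h$ and all levels $-1\le j<k$.

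- **(T1)** Every vertex lies in $\tilde O(b)$ trees in total.
- **(T2)** In a tree of scale $h$ and level $j$, every root path has length at most $4kh$ and weight at most $16kb^{j+1}$.
- **(T3)** If a tame walk starts at $v$, has length at most $h$, and uses only edges of rank at most $j$, then all its vertices lie in $T_{h,j}(v)$.

The first two follow directly from Lemma 2. For (T3) with $j\ge0$, Lemma 4(a) shows that the walk has $\mu$-length at most $\frac12+\frac12$. For $j=-1$, the walk has no edges.

**Links.** A *link* is a walk in $G$ with a unique name and a nonempty set of edges, called its *clients*. Clients need not lie on the walk. There are two kinds of links.

- Every edge is a link, and is its own only client.
- Let $\{T,T'\}$ be a pair of distinct trees of the same scale. Its clients are the edges that have an endpoint in $V(T)\cap V(T')$ and whose rank is at least the levels of both trees. If the pair has a client, we create $\mathrm{link}(T,T')$ with these clients. Its walk goes in $T$ from the root of $T$ to an arbitrary fixed vertex of $V(T)\cap V(T')$, and then in $T'$ to the root of $T'$.

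The *record* of a link consists of its name, its two ends and its length. There are polynomially many links, so a record takes $O(1)$ words.

**Labels.**

- $L(v)$ contains the name of $v$ and the record of every $\mathrm{link}(T,T')$ with $v\in V(T)\cap V(T')$.
- $L(e)$ has one entry for each pair $(\lambda,a)$ such that $\lambda$ is a link whose walk uses $e$, and $a=xy$ is a client of $\lambda$. The entry contains the name of $\lambda$, the record of $a$, and the labels $L(x)$ and $L(y)$.

Thus a failure that destroys a link reveals all the clients of that link. The whole construction takes deterministic polynomial time.

### 3.2 Size

The point is that heavy links have only high-rank clients, and high-rank edges are rare.

By (T1), a vertex lies in $\tilde O(b^2)$ pairs of trees. Hence every vertex label, and every entry of an edge label, has size $\tilde O(b^2)$. For the same reason, an edge $a$ is a client of $\tilde O(b^2)$ links other than itself. By (T2), each of these has weight at most $32kb^{\mathrm{rank}(a)+1}$.

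Let $\nu(e)$ be the number of entries of $L(e)$. Exchanging the order of summation and using Lemma 4(b),
$$\sum_e w(e)\,\nu(e)\ \le\ \sum_{a\in E}\ \sum_{\lambda\text{ with client }a} w(\lambda)\ \le\ W+\tilde O(b^3)\sum_{a\in E} b^{\mathrm{rank}(a)}\ =\ \tilde O(b^3)\,W .$$
Multiplying by the size of an entry gives $\sum_e w(e)|L(e)|=\tilde O(b^5)\,W$. The hidden factors do not depend on $w$, so one value of $\alpha$ works for all weightings.

### 3.3 Decoding

Fix a query $(p,q,F)$. We say that:

- a link is *broken* if its walk uses an edge of $F$;
- an edge is *exposed* if it is a client of a broken link;
- a vertex is *known* if it is $p$, $q$, or an endpoint of an exposed edge.

Every link has a client, so the first fields of the entries in the labels of $F$ name exactly the broken links. The decoder also sees the record of every exposed edge and the label of every known vertex. Each edge of $F$ is exposed, being its own client, so its endpoints are known.

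The decoder builds a graph $H$, starting from the vertices $p$ and $q$. For each record it sees whose link is not broken, it adds an edge of the recorded length between the recorded ends. It returns $\hat d=\mathrm{dist}_H(p,q)$. Sorting the names and running Dijkstra's algorithm take near-linear time.

Every edge of $H$ represents a walk of the same length in $G-F$. Hence $\hat d\ge\mathrm{dist}_{G-F}(p,q)$.

### 3.4 Stretch

**Claim.** *Let $Q$ be a tame walk between known vertices $u$ and $v$ that uses no exposed edge. Then $\mathrm{dist}_H(u,v)\le 32k^2\,\ell(Q)$.*

*Proof.* We may assume that $Q$ has an edge. Then $1\le\ell(Q)\le 4n\max_e\ell(e)$, so there is a scale $h$ with $\ell(Q)\le h<2\ell(Q)$. Let $J$ be the largest rank on $Q$. By (T3), some tree $T^*$ of scale $h$ and level $J$ contains every vertex of $Q$.

We connect $u$ to the root of $T^*$ in $H$. Put $T_j=T_{h,j}(u)$ for $-1\le j<J$, and put $T_J=T^*$. All these trees contain $u$.

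Fix $j\in\{0,\dots,J\}$. Walking along $Q$ from $u$, let $a$ be the first edge of rank at least $j$, and let $x$ be the vertex at which we enter $a$. The part of $Q$ before $a$ is tame, has length at most $h$, and uses only ranks at most $j-1$. By (T3) and the choice of $T^*$, the vertex $x$ lies in both $T_{j-1}$ and $T_j$. Hence $\mathrm{link}(T_{j-1},T_j)$ exists and has $a$ as a client.

This link is not broken, because its client $a$ is not exposed. The decoder sees its record, because the record is in $L(u)$ and $u$ is known. So $H$ has an edge between the roots of $T_{j-1}$ and $T_j$. By (T2), this edge has length at most $8kh$.

These $J+1\le k$ edges lead from $u$, the root of $T_{-1}$, to the root of $T^*$. Their total length is at most $8k^2h$. The same argument applies to $v$, using the reversal of $Q$ and the same tree $T^*$. Therefore $\mathrm{dist}_H(u,v)\le16k^2h\le32k^2\ell(Q)$. ∎

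Now suppose $D=\mathrm{dist}_{G-F}(p,q)$ is finite, and take the walk given by Lemma 3. Its tame pieces have known ends. Cut each piece immediately before and after every occurrence of an exposed edge. Each resulting part is of one of two kinds:

- A single exposed edge. It is not in $F$, so it appears in $H$ with its exact length.
- A tame walk between known vertices with no exposed edge. The Claim applies to it.

Summing over the parts gives $\hat d\le32k^2\cdot3D=96k^2D$. This proves Proposition 5. ∎

## 4. From average size to worst-case size

*Proof of Theorem 1.* Put
$$r=\lfloor f\log_2(3m)\rfloor+1,\qquad \tau=\alpha r,\qquad w_1\equiv1 .$$
In round $t=1,\dots,r$, apply Proposition 5 to $w_t$ to get labels $L_t$, and set
$$g_t(e)=\min\{1,\ |L_t(e)|/\tau\},\qquad w_{t+1}(e)=w_t(e)\,(1+g_t(e)).$$

Let $W_t$ be the total of $w_t$. Proposition 5 gives
$$W_{t+1}\le W_t+\frac{\alpha W_t}{\tau}=\Big(1+\frac1r\Big)W_t .$$
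By induction, $W_t\le(1+1/r)^{t-1}m\le3m$ for all $t\le r+1$, so every $w_t$ is indeed a weighting. Since $2^x\le1+x$ on $[0,1]$, every edge $e$ satisfies $2^{\sum_t g_t(e)}\le w_{r+1}(e)\le3m$. That is,
$$\sum_{t=1}^r g_t(e)\le\log_2(3m).\tag{$*$}$$

**Final labels.** A vertex $v$ stores $L_1(v),\dots,L_r(v)$. An edge $e$ stores the pair $(t,L_t(e))$ for each round $t$ with $|L_t(e)|<\tau$, and *omits* the other rounds.

**Size.** A vertex label has $O(\alpha r)$ words. In each round that $e$ stores, $|L_t(e)|=\tau g_t(e)$. By $(*)$, the label of $e$ therefore has at most $\tau\log_2(3m)+O(r)$ words. Both bounds are $\tilde O(fb^5)$.

**Decoding.** If $e$ omits round $t$, then $g_t(e)=1$. By $(*)$, each edge omits at most $\log_2(3m)$ rounds. The edges of $F$ together omit at most $f\log_2(3m)<r$ rounds, so some round $t$ is stored by all of them. The decoder finds such a round by scanning the labels, and runs the decoder of Proposition 5 on $L_t$. The stretch is $96k^2$. The time is near-linear in the size of the input labels, which is $\tilde O(f^2b^5)$.

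**Construction time.** There are $r=O(m\log n)$ rounds. Every weight is at most $3m$ and is an integer multiple of $\tau^{-r}$, so it has polynomially many bits. The construction is thus deterministic and runs in polynomial time.

Choosing $k$ as at the start of Section 2 completes the proof. ∎

## 5. The distance oracle

From their labels, the authors of [HLRS26] derive an oracle with stretch $O(k^4)$, space $\tilde O(f^4n^{1+1/k})$ and query time $\tilde O(f^5n^{1/k})$ (their Corollary 1.2). To bound its space, they also show that all but $\tilde O(n^{1+1/k})$ of their edge labels are bare identifiers (in their Theorem 5.1). Our labels do not have this auxiliary property, but the oracle follows directly, again with better bounds. We let the name of an edge include its endpoints.

**Corollary 6.** *In the setting of Theorem 1, there is a deterministic distance oracle for $f$ edge failures with stretch $O(k^2)$, space $\tilde O(f^2n^{1+1/k})$, query time $\tilde O(f^2n^{1/k})$ and polynomial construction time.*

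*Proof.* Store all vertex labels, and the labels of those edges that lie in some tree in some round. By (T1), there are $\tilde O(rnb)$ such edges, so the space is $\tilde O(f^2nb^6)$.

Any other edge lies on no link except itself. In each round, its label consists only of its own name and record and the labels of its endpoints. If it fails, we rebuild this label at query time. Its length is not needed, because the decoder discards broken links. Rescaling $k$ by a constant gives the stated bounds. ∎

## References

- **[ABKCM02]** Y. Afek, A. Bremler-Barr, H. Kaplan, E. Cohen, M. Merritt. Restoration by path concatenation: fast recovery of MPLS paths. *Distributed Computing* 15, 2002.
- **[AHK12]** S. Arora, E. Hazan, S. Kale. The multiplicative weights update method: a meta-algorithm and applications. *Theory of Computing* 8, 2012.
- **[AP90]** B. Awerbuch, D. Peleg. Sparse partitions. FOCS 1990.
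- **[CCFK17]** S. Chechik, S. Cohen, A. Fiat, H. Kaplan. $(1+\varepsilon)$-approximate $f$-sensitive distance oracles. SODA 2017.
- **[DP21]** M. Dory, M. Parter. Fault-tolerant labeling and compact routing schemes. PODC 2021.
- **[HHZ21]** B. Haeupler, D. E. Hershkowitz, G. Zuzic. Tree embeddings for hop-constrained network design. STOC 2021.
- **[HLRS26]** B. Haeupler, Y. Long, A. Roeyskoe, T. Saranurak. A constant-approximation distance labeling scheme under polynomially many edge failures. arXiv:2604.01829, 2026.
- **[Lon26]** Y. Long. Vertex-failure distance oracles and labeling schemes: compact and constant-approximate. arXiv:2610.02016, 2026.
- **[Lov75]** L. Lovász. On the ratio of optimal integral and fractional covers. *Discrete Mathematics* 13, 1975.
- **[LPS26]** Y. Long, S. Pettie, T. Saranurak. Deterministic edge-fault-tolerant connectivity labeling schemes with nearly optimal label size. arXiv:2609.09031, 2026.
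- **[Räc08]** H. Räcke. Optimal hierarchical decompositions for congestion minimization in networks. STOC 2008.
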